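# Local solvability under condition (Ψ) with a loss of 5/4 derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study local solvability for pseudo-differential operators of principal type. N. Dencker proved that the Nirenberg–Treves condition (Ψ) implies local solvability, and N. Lerner showed in 2006 that at most 3/2 derivatives are lost with respect to the elliptic case. The optimal loss is not known. We prove that it is not 3/2: under condition (Ψ), at most 5/4 derivatives are lost, in any dimension and for arbitrary matrix-valued lower-order terms. We analyze an ordinary differential equation at each point of phase space and then quantize. The new ingredient is a bounded Lyapunov function for this equation, whose time derivative controls its square after quantization.

**Contents.** 1. Introduction. 2. Main assumption and result. 3. Proof of Theorem 2.2. 4. Proof of Theorem 1.2. Appendix A. Symbols and operators.

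## 1. Introduction

We consider the equation
$$Pu=f,\tag{1.1}$$
where $P$ is a properly supported classical pseudo-differential operator of order $m$ in an open subset of $\mathbb R^n$. It acts on $\mathbb C^N$-valued functions and has a scalar principal symbol $p(x,\xi)\,\mathrm{Id}$. We assume that $P$ is of principal type:
$$p(x,\xi)=0,\quad \xi\neq0\quad\Longrightarrow\quad\partial_\xi p(x,\xi)\neq0.\tag{1.2}$$

This article is concerned with the regularity of local solutions to (1.1). After a review of earlier work (Section 1.1), we state the solvability result, Theorem 1.2. It follows from an estimate for evolution equations, Theorem 2.2, whose proof is outlined in Section 2.4.

### 1.1. Condition (Ψ) as a criterion for solvability

The symbol $p$ satisfies *condition* (Ψ) if the following holds for every non-vanishing homogeneous function $e$ on a conic open set: $\operatorname{Im}(ep)$ does not change sign from $-$ to $+$ along the oriented null bicharacteristics of $\operatorname{Re}(ep)$.

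L. Nirenberg and F. Treves [NT] conjectured that (Ψ) is equivalent to local solvability. Necessity is due to R. Moyer and L. Hörmander; see Section 26.4 of [H]. Sufficiency, with a loss of one derivative, was proved by R. Beals and C. Fefferman [BF] for differential operators, and by N. Lerner [L1] in dimension two.

In higher dimensions a loss of one derivative is not enough. Lerner [L2] constructed a first-order operator which satisfies (Ψ) and is not solvable in $L^2$.

N. Dencker [D1] proved the conjecture with a loss of two derivatives, which he later reduced to $3/2+\varepsilon$. Lerner [L3] obtained the loss $3/2$ (see also [L4]), and Dencker [D2] extended that bound to systems with constant characteristics. To our knowledge the exponent $3/2$ has not been lowered since, and it was not known whether it is optimal.

### 1.2. The loss of derivatives

**Definition 1.1.** The operator $P$ is *locally solvable with a loss of $\lambda$ derivatives* if, for every $x_0$ and every $s\in\mathbb R$, there is a neighborhood $V$ of $x_0$ with the following property: for every $f\in H^s(\mathbb R^n)$, some $u\in H^{s+m-\lambda}(\mathbb R^n)$ satisfies (1.1) in $V$.

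**Theorem 1.2.** *Under* (1.2) *and condition* (Ψ), *the operator $P$ is locally solvable with a loss of $5/4$ derivatives.*

### 1.3. Remarks

Theorem 1.2 settles the optimality of $3/2$ in the negative. It does not determine the optimal loss. By [L2], the value $1$ is not admissible, and we do not know whether every $1+\varepsilon$ is.

For a first-order operator, such as the one in [L2], a source in $L^2$ now has a solution in $H^{-1/4}$, where the general theory gave $H^{-1/2}$.

The proof uses constructions from [D1], but none of the estimates of [D1, L3]. It needs neither the Fefferman–Phong inequality nor a non-constant metric on phase space.

## 2. Main assumption and result

### 2.1. The model equation

Let $X\in\mathbb R^{2d}$ denote the phase space variable, $\nabla$ the gradient in $X$, and $a^w$ the Weyl quantization of $a$. Let $\Lambda\ge1$ and $T>0$.

**Assumption 2.1.** The function $q$ is real and continuous on $[-T,T]\times\mathbb R^{2d}$, and smooth in $X$. It satisfies
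$$|\partial_X^\alpha q|\le C_\alpha\Lambda^{1-|\alpha|/2}\quad\text{for all }\alpha,\tag{2.1}$$
$$q(t,X)>0,\quad s>t\quad\Longrightarrow\quad q(s,X)\ge0.\tag{2.2}$$

We also allow a matrix-valued symbol $b(t,X)$, continuous in $t$, such that
$$|\partial_X^\alpha b|\le C_\alpha\Lambda^{-1/2}\langle\nabla q\rangle\quad\text{for all }\alpha.\tag{2.3}$$
This is the size of the commutator of $q^w$ with an operator of order zero.

### 2.2. The a priori estimate

**Theorem 2.2.** *There are $T_0,C>0$, depending only on $d$, $N$ and the $C_\alpha$, such that the following holds under Assumption 2.1 and* (2.3) *if $T\le T_0$. If $u\in C^1_c((-T,T);L^2(\mathbb R^d;\mathbb C^N))$ and*
$$\partial_tu-q^wu=f+b^wz,$$
*then, with norms in $L^2([-T,T]\times\mathbb R^d)$,*
$$\|u\|\le C\big(T\Lambda^{1/4}\|f\|+T^{1/2}\|z\|\big).\tag{2.4}$$

The corresponding factor in [L3] is $\Lambda^{1/2}$.

### 2.3. Comments on Assumption 2.1

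At fixed $X$ the model becomes the ordinary differential equation $\partial_tS=qS$. Its solution is the *symbolic flow*, in the terminology of [LNT]. By (2.2), $|S|$ first decreases and then increases, so this equation satisfies (2.4) with no power of $\Lambda$. The difficulty is to pass from the symbol to the operator near the transition from decay to growth.

Lerner, Nguyen and Texier [LNT], building on [T], make this passage at the transition from hyperbolicity to ellipticity. They move to the frame of the real bicharacteristics, solve the differential equation at each $X$, and quantize the solution. This requires $S$ to be at most polynomially large, whereas here $S$ can be exponentially large in $\Lambda$. Our argument resembles theirs in two ways.

- For the principal part, we quantize a Lyapunov function of the symbolic flow. This is a function $\mathfrak m(t,X)$ which increases in $t$ and has essentially the sign of $q$, so that $\mathfrak m|S|^2$ increases.
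- The terms of order zero cannot be absorbed in (2.4), because of the factor $\Lambda^{1/4}$. We remove them by quantizing their symbolic flow, and the resulting commutator is the term $b^wz$. Related conjugations are used in [D1, D2, L3].

### 2.4. On the proof of Theorem 2.2

This section is informal. Three ingredients are due to Dencker [D1]: the signed distance $\delta$ to the transition set, the use of its Wick quantization as a multiplier, and a weight $\mu\gtrsim\Lambda^{-1/2}$ which measures how far $\delta$ is from an affine function. Our envelopes $\delta_\pm$ are a variant of his correction to $\delta$.

In [D1, L3] the multiplier has size $|\delta|$, which can be as large as $\Lambda^{1/2}$, and the positive term it produces is in general only $\Lambda^{-1/2}\langle\delta\rangle^2$. We construct a *bounded* multiplier $M$ which produces the positive term $M^2+\Lambda^{-1/2}$. This gives the exponent $1/4$.

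To produce $M^2$, one would like to add to the multiplier a term which behaves like $t\delta^2$ near $\delta=0$. The Wick quantization adds a constant to $\delta^2$. That constant moves the zero of the multiplier away from the zero of $q$, which destroys the estimate.

However, $\delta$ is close to an affine function of slope *exactly one*. The constant is therefore universal, up to $O(\mu)$, and we subtract it. The term $M^2$ then also absorbs the errors in a first-order division of $q^w$ by $M$, which keeps the proof short.

## 3. Proof of Theorem 2.2

Implicit constants are independent of $\Lambda,T,t$ and $X$. We often omit $t$. Weights, the classes $S(w)$, the notation $O_X(\cdot)$, the norms $\|\cdot\|_w$ and the Gaussians $\Gamma$, $\gamma$ are defined in Appendix A.

### 3.1. The distance to the transition

Let
$$\Omega_+(t)=\{X:\ q(s,X)>0\text{ for some }s\le t\},\qquad \Omega_-(t)=\{X:\ q(s,X)<0\text{ for some }s\ge t\}.$$
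These sets are open, and they are disjoint by (2.2). We have $\pm q(t,\cdot)\ge0$ on $\Omega_\pm(t)$, and $q(t,\cdot)=0$ outside their union. Set
$$\delta(t,X)=\min\big(\operatorname{dist}(X,\Omega_+(t)^c),\Lambda^{1/2}\big)-\min\big(\operatorname{dist}(X,\Omega_-(t)^c),\Lambda^{1/2}\big).$$

Then $\delta$ is nondecreasing in $t$ and $1$-Lipschitz in $X$. On the open ball $B(X,|\delta(X)|)$ we have $\delta(X)q\ge0$. If $|\delta(X)|<\Lambda^{1/2}$, then $q$ vanishes at some point at distance $|\delta(X)|$ from $X$. By (2.1), it follows that
$$W:=1+|q|+|\nabla q|\lesssim\langle\delta\rangle\langle\nabla q\rangle+\langle\delta\rangle^2.\tag{3.1}$$

Since $\nabla^2q$ is bounded, $W$ and $\langle\nabla q\rangle$ are weights, and $q\in S(W)$. The function
$$\varrho:=\min\big(1,\langle\delta\rangle^2/\langle\nabla q\rangle\big)\gtrsim\Lambda^{-1/2}$$
is also a weight.

**Lemma 3.1.** *For each $(t,X)$ there is a unit vector $\nu$ such that, for all $Y$,*
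$$|\delta(X+Y)-\delta(X)-\nu\cdot Y|\lesssim\varrho(X)\langle Y\rangle^2.$$

*Proof.* If $\varrho(X)$ is bounded below, any $\nu$ will do. So let $\varrho(X)$ be small. Then $|\nabla q(X)|$ is large compared with $\langle\delta(X)\rangle$, and in particular $|\delta(X)|<\Lambda^{1/2}$. Let $X_0$ be a zero of $q$ at distance $|\delta(X)|$ from $X$. We have $|\nabla q(X_0)|\ge|\nabla q(X)|/2$.

Choose $C_*$ with $|\nabla q|\le C_*\Lambda^{1/2}$ and $\|\nabla^2q\|\le C_*$. Put
$$\nu=\nabla q(X_0)/|\nabla q(X_0)|,\qquad r=|\nabla q(X_0)|/C_*\le\Lambda^{1/2}.$$
By Taylor's formula, $\pm q>0$ on $B(X_0\pm r\nu,r)$. Hence $\pm\delta(X_0\pm r\nu)\ge r$. Since $\delta$ is $1$-Lipschitz,
$$r-|Z-r\nu|\le\delta(X_0+Z)\le|Z+r\nu|-r.$$
As $|Z\pm r\nu|\le r\pm\nu\cdot Z+|Z|^2/(2r)$, we obtain
$$|\delta(X_0+Z)-\nu\cdot Z|\le|Z|^2/(2r).$$
Apply this with $Z=X-X_0$ and with $Z=X-X_0+Y$. ∎

### 3.2. The envelopes

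With $s$ ranging in $[-T,T]$, define
$$\delta_-(t,X)=\sup_{s\le t}(\delta-\varrho)(s,X),\qquad\delta_+(t,X)=\inf_{s\ge t}(\delta+\varrho)(s,X),\qquad\mu=\delta_+-\delta_-.$$
The functions $\delta_\pm$ are nondecreasing in $t$ and Lipschitz in $X$. They satisfy $0\le\pm(\delta_\pm-\delta)\le\varrho$. With (3.1), this gives
$$\Lambda^{-1/2}\lesssim\mu\le2\varrho\le2,\qquad\mu W\lesssim\langle\delta\rangle^3.\tag{3.2}$$

**Lemma 3.2.** *The function $\mu$ is a weight. For each $(t,X)$ there is a unit vector $\nu$ such that the affine function $\ell(Z)=\delta(X)+\nu\cdot(Z-X)$ satisfies*
$$|\delta(Z)-\ell(Z)|\lesssim\mu(X)\langle Z-X\rangle^2\quad\text{for all }Z.\tag{3.3}$$

*Proof.* Choose $t_1\le t\le t_2$ such that
$$\delta(t_2,X)-\delta(t_1,X)+\varrho(t_1,X)+\varrho(t_2,X)\le2\mu(t,X).\tag{3.4}$$
Let $\nu_1,\nu_2$ be given by Lemma 3.1 at times $t_1,t_2$. For all $Y$,
$$0\le\delta(t_2,X+Y)-\delta(t_1,X+Y)=(\nu_2-\nu_1)\cdot Y+O\big(\mu(t,X)\langle Y\rangle^2\big).$$
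Taking for $Y$ the unit vector opposite to $\nu_2-\nu_1$, we find $|\nu_2-\nu_1|\lesssim\mu(t,X)$. The difference above is thus $O(\mu(t,X)\langle Y\rangle^2)$.

Since $\delta(t_1)\le\delta(t)\le\delta(t_2)$, we obtain (3.3) with $\nu=\nu_1$. Finally, $\mu(t,X+Y)$ is at most the left-hand side of (3.4) evaluated at $X+Y$, which is $O(\mu(t,X)\langle Y\rangle^3)$. ∎

We will use two further weights:
$$\mu_\flat=\mu\langle\delta\rangle^{-20},\qquad\mu_\sharp=\min\big(1,\mu\langle\delta\rangle^{16}\big).$$
By (3.2),
$$\mu_\sharp\gtrsim\Lambda^{-1/2},\qquad W\mu_\flat\lesssim(\mu_\sharp W)^{1/2}.\tag{3.5}$$

### 3.3. Functions of the distance

Let $\mathcal F$ be the algebra of smooth real functions $g$ on $\mathbb R$ such that $|g^{(j)}(s)|\lesssim_j\langle s\rangle^{-20}$ for all $j\ge1$. Write $\tilde g=g*\gamma$ and $\tilde\delta=\delta*\Gamma$.

The derivatives of $\tilde\delta$ of positive order are bounded. By (3.3), $\tilde\delta=\ell+O_X(\mu)$. Here and below, a weight inside $O_X(\cdot)$ is evaluated at $X$.

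**Lemma 3.3.** *For $g,g_1,g_2\in\mathcal F$,*
$$g(\tilde\delta)=g(\ell)+O_X(\mu_\flat),\tag{3.6}$$
$$g(\delta)*\Gamma-\tilde g(\tilde\delta)\in S(\mu_\flat),\qquad g_1(\tilde\delta)\#g_2(\tilde\delta)-(g_1g_2)(\tilde\delta)\in S(\mu_\flat).\tag{3.7}$$

*Proof.* Write
$$g(\tilde\delta)-g(\ell)=(\tilde\delta-\ell)\int_0^1g'\big(\ell+s(\tilde\delta-\ell)\big)\,ds.$$
At the point $Z$, the argument of $g'$ lies within $O(\langle Z-X\rangle)$ of $\delta(X)$, and its derivatives are bounded. The integral is therefore $O_X(\langle\delta\rangle^{-20})$. This proves (3.6).

In the same way, $|g(\delta)-g(\ell)|(Z)\lesssim\mu_\flat(X)\langle Z-X\rangle^{22}$. Since $|\nu|=1$, we have $g(\ell)*\Gamma=\tilde g(\ell)$. Hence $g(\delta)*\Gamma=\tilde g(\ell)+O_X(\mu_\flat)$. Together with (3.6), this gives the first part of (3.7). The second part follows from (3.6), (A.1) and (A.2). ∎

### 3.4. The symbol near the transition

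**Lemma 3.4.** *There is $c_0\in(0,1)$ such that, if $\mu_\sharp(X)\le c_0$, then for some constant $a=a(t,X)\ge0$,*
$$q=a\ell+O_X\big((\mu_\sharp W)^{1/2}\big).$$

*Proof.* Let $\lambda=\langle\delta(X)\rangle$ and $X_1=X-\delta(X)\nu$. By (3.3),
$$|\delta(X_1+Z)-\nu\cdot Z|\le\eta\langle Z\rangle^2,\qquad\eta:=C\mu(X)\lambda^2.$$
We have $\eta\gtrsim\Lambda^{-1/2}$, and $\eta\le1/10$ if $c_0$ is small. Moreover,
$$\pm q(X_1+Z)\ge0\quad\text{if}\quad\pm\nu\cdot Z>\eta\langle Z\rangle^2.\tag{3.8}$$
Let $q_0,q_1,q_2$ be the value, the gradient and the Hessian of $q$ at $X_1$. By (2.1), the derivatives of $q$ of order at least three are $O(\eta)$.

*The Hessian.* Let $1\le R\le1/(10\eta)$ and $Z\in B(2R\nu,R)$. By (3.8), $q(X_1+Z)\ge0\ge q(X_1-Z)$. Hence
$$|q(X_1+Z)+q(X_1-Z)|\le q(X_1+Z)-q(X_1-Z).$$
Taylor's formula gives $|2q_0+Z\cdot q_2Z|\lesssim|q_1|R+\eta R^3$ on this ball. All norms on polynomials of degree two are equivalent, so after scaling we obtain $|q_2|\lesssim|q_1|/R+\eta R$. We choose $R=\min\big((\langle q_1\rangle/\eta)^{1/2},1/(10\eta)\big)$ and find
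$$|q_2|\lesssim\sigma:=(\eta\langle q_1\rangle)^{1/2}+\eta\langle q_1\rangle.$$

*The affine part.* For $|Z|\le2$ we now have $q(X_1+Z)=q_0+q_1\cdot Z+O(\sigma)$. Apply (3.8) to $Z=Z'\pm3\eta\nu$, where $Z'\perp\nu$ and $|Z'|\le1$. This gives $|q_0+q_1\cdot Z'|\lesssim\sigma$. Applying (3.8) to $Z=\nu$ then gives $q_1\cdot\nu\ge-C\sigma$.

With $a=\max(q_1\cdot\nu,0)$, we conclude that $q-a\ell=O_{X_1}(\sigma)$, with cubic growth. Hence $q-a\ell=O_X(\sigma\lambda^3)$.

Finally $\langle q_1\rangle\lesssim W(X)\lambda$, so that $\eta\langle q_1\rangle\lesssim\mu W\lambda^3\lesssim\lambda^6$ by (3.2). Therefore
$$\sigma\lambda^3\lesssim(\mu W)^{1/2}\lambda^{15/2}\le(\mu_\sharp W)^{1/2}.\qquad∎$$

### 3.5. The multiplier

Let $\varphi(s)=\langle s\rangle^{-20}$. The function $\tilde\varphi$ is even and strictly decreasing on $\mathbb R_+$, and $\tilde\varphi''(0)<0$. Hence
$$\tilde\varphi(0)-\tilde\varphi=k^2,$$
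where $k\in\mathcal F$ is odd, $k'(0)>0$, and $|k|$ is bounded below away from $0$.

For $0<\kappa\le1/20$, to be fixed shortly, set
$$F_\pm(s)=\int_0^s\varphi\ \pm\ \kappa\big(\tilde\varphi(0)-\varphi(s)\big).$$
Then $\varphi/2\le F_\pm'\le3\varphi/2$. The constant $\tilde\varphi(0)$ is the subtraction announced in Section 2.4. It ensures that $\tilde F_\pm(0)=0$.

With $\theta=(t+T)/(2T)\in[0,1]$, define
$$\mathfrak m=(1-\theta)F_-(\delta_-)+\theta F_+(\delta_+),\qquad M=\mathfrak m^{\rm Wick}=\tilde{\mathfrak m}^w,\qquad\tilde{\mathfrak m}=\mathfrak m*\Gamma.$$
The functions $F_\pm(\delta_\pm)$ are nondecreasing in $t$. For each $X$ we therefore have, in the sense of distributions,
$$\partial_t\mathfrak m\ge\frac{\mathfrak g}{2T},\qquad\mathfrak g:=F_+(\delta_+)-F_-(\delta_-).\tag{3.9}$$

Let $G=(1-\theta)\tilde F_-+\theta\tilde F_+\in\mathcal F$. Then $G(0)=0$ and $\tilde\varphi/2\le G'\le3\tilde\varphi/2$. All bounds on $G$ below are uniform in $\theta$. Since $|F_\pm(\delta_\pm)-F_\pm(\delta)|\lesssim\mu_\flat$, Lemma 3.3 gives
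$$\tilde{\mathfrak m}-G(\tilde\delta)\in S(\mu_\flat).\tag{3.10}$$

Fix $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$. The functions $G/k$, $(1-\chi)/G$ and $s\chi(s)/G(s)$ belong to $\mathcal F$.

**Lemma 3.5.** *If $\kappa$ is a small enough constant, then for all $t$ and all $u\in L^2$,*
$$\|Mu\|^2+\|u\|^2_{\mu_\sharp^{1/2}}\lesssim\langle\mathfrak g^{\rm Wick}u,u\rangle.$$

*Proof.* We have $\delta-1\le\delta_-\le\delta\le\delta_+\le\delta+1$ and $F'_\pm\ge\varphi/2$. Hence
$$\mathfrak g\ge c_1\mu_\flat+(F_+-F_-)(\delta)=c_1\mu_\flat+2\kappa\big(\tilde\varphi(0)-\varphi(\delta)\big),$$
with $c_1>0$ independent of $\kappa$. By (3.7),
$$\big(\tilde\varphi(0)-\varphi(\delta)\big)*\Gamma-k(\tilde\delta)\#k(\tilde\delta)\in S(\mu_\flat),$$
and this symbol does not depend on $\kappa$. By (A.3) and (A.4),
$$\langle\mathfrak g^{\rm Wick}u,u\rangle\ge(c_1-C\kappa)\|u\|^2_{\mu_\flat^{1/2}}+2\kappa\|k(\tilde\delta)^wu\|^2.$$
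We fix $\kappa$ so that $C\kappa\le c_1/2$.

By (3.7) and (3.10), modulo $S(\mu_\flat)$,
$$\tilde{\mathfrak m}\equiv\frac Gk(\tilde\delta)\,\#\,k(\tilde\delta),\qquad 1\equiv\chi(\tilde\delta)+\frac{1-\chi}G(\tilde\delta)\,\#\,\tilde{\mathfrak m}.$$
The first relation gives
$$\|Mu\|\lesssim\|k(\tilde\delta)^wu\|+\|u\|_{\mu_\flat^{1/2}}.$$
In the second, $\chi(\tilde\delta)\in S(\langle\delta\rangle^{-18})$. Since $\mu_\sharp^{1/2}\langle\delta\rangle^{-18}\le\mu_\flat^{1/2}$ and $\mu_\sharp\le1$, it gives
$$\|u\|_{\mu_\sharp^{1/2}}\lesssim\|u\|_{\mu_\flat^{1/2}}+\|Mu\|.\qquad∎$$

### 3.6. Division by the multiplier

Define the real symbol
$$A=\frac{\tilde\delta\,\chi(\tilde\delta)}{G(\tilde\delta)}\,\nabla q\cdot\nabla\tilde\delta+\frac{1-\chi(\tilde\delta)}{G(\tilde\delta)}\,q\ \in S(W).$$

**Lemma 3.6.** *We have*
$$q-A\#\tilde{\mathfrak m}\in S\big((\mu_\sharp W)^{1/2}\big),\tag{3.11}$$
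*and for some $c>0$ and all $v\in L^2$,*
$$\langle A^wv,v\rangle\ge c\|v\|^2_{W^{1/2}}-C\|v\|^2.\tag{3.12}$$

*Proof.* Fix $X$. Let $\lambda=\langle\delta(X)\rangle$, $\varepsilon=(\mu_\sharp W)^{1/2}(X)\le W(X)^{1/2}$ and $\vartheta=1/19$. We prove that
$$q-A\#\tilde{\mathfrak m}=O_X(\varepsilon).$$
We also construct a function $A_X\ge0$ of $\ell$ such that
$$A=A_X+O_X(W^{1-\vartheta}),\qquad|\partial^\alpha A_X|\lesssim_\alpha A_X,\qquad\frac{W(X)}{\langle Y\rangle}\lesssim1+A_X(X+Y)\lesssim W(X)\langle Y\rangle.\tag{3.13}$$

*First case: $\mu_\sharp(X)\le c_0$.* By Lemma 3.4, $q=a\ell+O_X(\varepsilon)$. Evaluating $q$ and $\nabla q$ at $X$ shows that $1+a\lambda$ is comparable to $W(X)$. By (3.2) we have $\mu W\lesssim\varepsilon$ at $X$, so that
$$\nabla q\cdot\nabla\tilde\delta=a+O_X(\varepsilon).$$
With (3.5) and (3.6), we obtain
$$A=A_X+O_X(\varepsilon),\qquad A_X:=a\,\ell/G(\ell).$$
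The function $s/G(s)$ is comparable to $\langle s\rangle$, and its derivatives of positive order are bounded. This gives (3.13).

By (3.6) and (3.10), $\tilde{\mathfrak m}=G(\ell)+O_X(\mu_\flat)$. By (A.1), (A.2) and (3.5),
$$A\#\tilde{\mathfrak m}=a\ell+O_X(\varepsilon+W\mu_\flat)=q+O_X(\varepsilon).$$

*Second case: $\mu_\sharp(X)>c_0$.* Then $\varepsilon\gtrsim1$, and $W(X)\lesssim\lambda^{19}$ by (3.2). Let $\pm$ be the sign of $\delta(X)$, with either choice if $\delta(X)=0$.

For $g\in\mathcal F$ we have $g(\ell)=g(\pm\infty)+O_X(\lambda^{-19})$. Indeed, this follows from the decay of $g'$ when $|Z-X|\le|\delta(X)|/2$, and elsewhere $\langle Z-X\rangle\gtrsim\lambda$. With $G_\infty=G(\pm\infty)$, we deduce
$$\tilde{\mathfrak m}=G_\infty+O_X(\lambda^{-19}),\qquad A=q/G_\infty+O_X(1),\qquad A\#\tilde{\mathfrak m}=q+O_X(1).$$

Next we check that $|\nabla q(X)|\lesssim W(X)^{1-\vartheta}$. If $|\delta(X)|<1$, then $W(X)\lesssim1$ and there is nothing to prove. Otherwise $q$ does not change sign on the ball with center $X$ and radius
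$$\rho=\min(|\delta|,W^{1/2})(X)\gtrsim W(X)^\vartheta.$$
Taylor's formula then gives $|\nabla q(X)|\lesssim W(X)/\rho+\rho\lesssim W(X)^{1-\vartheta}$.

It follows that $W(X)\lesssim1+|q(X)|$. Thus (3.13) holds with the constant $A_X:=q(X)/G_\infty\ge0$.

This proves (3.11).

*Positivity.* By (3.13), $A+C_0$ is comparable to $W$ if $C_0$ is large. Hence $B=(A+C_0)^{1/2}\in S(W^{1/2})$ and $B^{-1}\in S(W^{-1/2})$. Let $B_X=(A_X+C_0)^{1/2}$. Then
$$B-B_X=\frac{A-A_X}{B+B_X}=O_X(W^{1/2-\vartheta}),\qquad B^{-1}-B_X^{-1}=O_X(W^{-1/2-\vartheta}).$$
Since $B_X$ is a function of $\ell$, (A.1) and (A.2) give
$$B\#B-(A+C_0)\in S(W^{1-\vartheta}),\qquad B^{-1}\#B-1\in S(W^{-\vartheta}).$$
By (A.4),
$$\|v\|^2_{W^{1/2}}\lesssim\|B^wv\|^2+\|v\|^2_{W^{1/2-\vartheta}},\qquad\|B^wv\|^2\le\langle A^wv,v\rangle+C\|v\|^2_{W^{(1-\vartheta)/2}}.$$
For every $\epsilon>0$ we have $W^{1-\vartheta}\le\epsilon W+C_\epsilon$, and (3.12) follows. ∎

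### 3.7. End of the proof

The preceding lemmas apply to each component of $u$. We test (3.9) against $|\mathcal Wu(t)(X)|^2$, which is nonnegative, $C^1$ and compactly supported in $t$. Integrating in $X$, we obtain
$$\frac1{2T}\int\langle\mathfrak g^{\rm Wick}u,u\rangle\,dt+2\operatorname{Re}\int\langle q^wu,Mu\rangle\,dt\le-2\operatorname{Re}\int\langle f+b^wz,Mu\rangle\,dt.\tag{3.14}$$

By (3.11), $q^w=A^wM+E^w$, where
$$|\langle E^wu,Mu\rangle|\lesssim\|u\|_{\mu_\sharp^{1/2}}\|Mu\|_{W^{1/2}}.$$
With (3.12), this gives
$$\operatorname{Re}\langle q^wu,Mu\rangle\ge\frac c2\|Mu\|^2_{W^{1/2}}-C\Big(\|Mu\|^2+\|u\|^2_{\mu_\sharp^{1/2}}\Big).$$
If $T$ is small, Lemma 3.5 absorbs the negative terms into the first term of (3.14). Therefore
$$\int\Big[\frac1T\Big(\|Mu\|^2+\|u\|^2_{\mu_\sharp^{1/2}}\Big)+\|Mu\|^2_{W^{1/2}}\Big]dt\lesssim\int\Big[\|f\|\,\|Mu\|+\|b^wz\|_{W^{-1/2}}\|Mu\|_{W^{1/2}}\Big]dt.$$

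By (2.1) and (2.3), $\Lambda^{-1/2}\langle\nabla q\rangle W^{-1/2}\lesssim\Lambda^{-1/4}$. Hence $\|b^wz\|_{W^{-1/2}}\lesssim\Lambda^{-1/4}\|z\|$. Young's inequality and (3.5) now yield
$$\Lambda^{-1/2}\int\|u\|^2dt\lesssim T^2\int\|f\|^2dt+T\Lambda^{-1/2}\int\|z\|^2dt.$$
This is (2.4). ∎

## 4. Proof of Theorem 1.2

We use the standard semiclassical calculus, including elliptic parametrices and Egorov's theorem [Z]. The semiclassical Weyl quantization is denoted by $\mathrm{op}_h$.

### 4.1. Reduction to an a priori estimate

We may assume that the kernel of $P$ has compact support. Set
$$L=\langle D\rangle^{5/4-s-m}P^*\langle D\rangle^{s-1/4},\qquad w=\langle D\rangle^{1/4-s}v.$$
The operator $L$ has order one, with principal symbol $|\xi|^{1-m}\bar p$ near $x_0$. We will prove that, for all smooth $v$ supported close enough to $x_0$,
$$\|w\|_{H^{-1/4}}\le C\|Lw\|_{L^2}+C\|w\|_{H^{-1}}.\tag{4.1}$$
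Equivalently,
$$\|v\|_{H^{-s}}\le C\|P^*v\|_{H^{5/4-s-m}}+C\|v\|_{H^{-s-3/4}}.$$

The last term can be dropped on a smaller neighborhood $V$, with a larger $C$. If it could not, Rellich's theorem would provide a distribution $v\ne0$ supported at $x_0$ with $P^*v=0$. Such a $v$ is a polynomial in $D$ applied to the Dirac mass. If $Q$ is the top-order part of that polynomial, then $\bar p(x_0,\xi)Q(\xi)\equiv0$. Hence $p(x_0,\cdot)\equiv0$, which contradicts (1.2).

The estimate without the last term gives Theorem 1.2 by the Hahn–Banach theorem.

### 4.2. The microlocal estimate

Let $\Theta\in C_c^\infty(\mathbb R^n\setminus0)$ equal $1$ for $1/4\le|\xi|\le4$. For $0<h\le1$, put
$$R_h=\|\Theta(hD)Lw\|+h^{1/4}\|\Theta(hD)w\|+h^2\|w\|_{H^{-1}}.$$

**Lemma 4.1.** *Let $1/2\le|\xi_0|\le2$. There are $C,T_1>0$ and $a\in C_c^\infty(\mathbb R^{2n})$, equal to $1$ near $(x_0,\xi_0)$, with the following property. For each $T\le T_1$ there is $h_T>0$ such that*
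$$h^{1/4}\|\mathrm{op}_h(a)w\|\le CT^{1/2}R_h$$
*whenever $h\le h_T$ and $v$ is supported in $B(x_0,T/4)$.*

*Proof.* If $p(x_0,\xi_0)\ne0$, ellipticity gives $\|\mathrm{op}_h(a)w\|\lesssim hR_h$, which suffices. Assume from now on that $p(x_0,\xi_0)=0$.

*Normal form.* By (1.2), we may write $x=(t,y)$ and $\xi=(\tau,\eta)$ so that $\partial_\tau p\neq0$ at $(x_0,\xi_0)$. We may also assume that $t=0$ at $x_0$. By Euler's identity, $\eta_0\ne0$.

Malgrange's preparation theorem ([H], Section 7.5) gives, near $(x_0,\xi_0)$,
$$\bar e\,|\xi|^{1-m}\bar p=\tau+\alpha(t,y,\eta)+i\beta(t,y,\eta).$$
Here $e\neq0$, the functions $\alpha$ and $\beta$ are real, and all three are homogeneous. By Malgrange's division theorem, the next term in the symbol is a multiple of $\tau+\alpha+i\beta$ plus a matrix independent of $\tau$.

There is thus a bounded semiclassical operator $E_h$, elliptic on a neighborhood $\mathcal O\subset\{1/4<|\xi|<4\}$ of $(x_0,\xi_0)$, such that microlocally in $\mathcal O$,
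$$iE_hL=\mathcal L+O(h),\qquad\mathcal L:=\partial_t+ih^{-1}\mathrm{op}_h(\alpha)-h^{-1}\mathrm{op}_h(\beta)-\mathrm{op}_h(r).\tag{4.2}$$
The symbol $r(t,y,\eta)$ is matrix-valued. We cut off $\alpha,\beta,r$ away from $\mathcal O$ so that they have compact support.

*Advected coordinates.* Let $\Phi_t$ be the Hamiltonian flow of $\alpha(t,\cdot)$ in $X=(y,\eta)$. Let $U(t)$ be the unitary solution to
$$\partial_tU=-ih^{-1}\mathrm{op}_h(\alpha)U,\qquad U(0)=\mathrm{Id}.$$
In the Weyl quantization, Egorov's theorem states that
$$U^*\mathrm{op}_h(c)U=\mathrm{op}_h(c\circ\Phi_t)+O(h^2)\quad\text{in operator norm, for }c\in C_c^\infty.$$
Hence
$$U^*\mathcal LU=\partial_t-h^{-1}\mathrm{op}_h(\beta\circ\Phi_t)-\mathrm{op}_h(r\circ\Phi_t)+O(h).\tag{4.3}$$

The curves $t\mapsto\Phi_t(X)$ are the projections of the null bicharacteristics of $\tau+\alpha$. By (Ψ), $\beta\circ\Phi_t$ does not change sign from $+$ to $-$, for $X$ near $X_0=(y_0,\eta_0)$ and $|t|\le T_1$.

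Choose nonnegative cut-offs $\psi(X)$ and $\zeta(X)$ supported in that neighborhood, with $\psi=1$ near $X_0$ and $\zeta=1$ near $\operatorname{supp}\psi$. Let
$$q=h^{-1}\zeta\,\beta\circ\Phi_t.$$
The unitary dilation $y\mapsto h^{1/2}y$ turns $\mathrm{op}_h(q)$ into the Weyl quantization of $q(t,h^{1/2}X)$. This symbol satisfies Assumption 2.1 with $\Lambda=1/h$. We take $T_1\le T_0$.

*The symbolic flow.* Let $S(t,X)$ be the invertible matrix solution to
$$\partial_tS+S\,(r\circ\Phi_t)=0,\qquad S(0,X)=\mathrm{Id},$$
and put $\Sigma=\psi S$.

If $T_1$ and $\operatorname{supp}\psi$ are small, the compact set
$$K=\{|t|\le T_1,\ (y,\eta)\in\Phi_t(\operatorname{supp}\psi),\ \tau+\alpha=0\}$$
lies in $\mathcal O$. Let $\chi_1\in C_c^\infty(\mathcal O)$ equal $1$ near $K$. Let $\theta_T\in C_c^\infty(-T,T)$ take values in $[0,1]$ and equal $1$ on $[-T/2,T/2]$. Define
$$z=U^*\mathrm{op}_h(\chi_1)w,\qquad u=\theta_T\,\mathrm{op}_h(\Sigma)z.$$
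Then $\|z\|\lesssim h^{-1/4}R_h$, and
$$\partial_tu-\mathrm{op}_h(q)u=f_1+f_2+f_3+[\mathrm{op}_h(\Sigma),\mathrm{op}_h(q)]\,\theta_Tz,$$
where
$$f_1=\theta_T'\,\mathrm{op}_h(\Sigma)z,\qquad f_2=\theta_T\big(\mathrm{op}_h(\partial_t\Sigma)+\mathrm{op}_h(\Sigma)\,\mathrm{op}_h(r\circ\Phi_t)\big)z,$$
$$f_3=\theta_T\,\mathrm{op}_h(\Sigma)\big(\partial_t-\mathrm{op}_h(q)-\mathrm{op}_h(r\circ\Phi_t)\big)z.$$

*Bounds on the source.* We treat the four terms in turn.

- Since $\theta_T'$ vanishes near the support of $v$, pseudolocality gives $\|f_1\|=O_T(h^\infty)\|w\|_{H^{-1}}$.
- By the equation for $S$, we have $\|f_2\|\lesssim h\|z\|$.
- By (4.3) and Egorov's theorem, up to an error $O(h)R_h+O(h)\|z\|$ with norm $o(1)R_h$, or $O(h^{3/4})R_h$ in total,
$$f_3=\theta_TU^*\mathrm{op}_h(\Sigma\circ\Phi_t^{-1})\big(\mathrm{op}_h(\chi_1)\mathcal Lw+[\mathcal L,\mathrm{op}_h(\chi_1)]w\big).$$
The first term is $O(R_h)$ by (4.2). The operator $\theta_T\,\mathrm{op}_h(\Sigma\circ\Phi_t^{-1})[\mathcal L,\mathrm{op}_h(\chi_1)]$ is bounded. By the choice of $\chi_1$, it is microsupported in $\mathcal O\setminus\{\tau+\alpha=0\}$, where $L$ is elliptic. The second term is therefore $O_T(h)R_h$.
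- After the dilation, the derivatives of $\Sigma$ of order $j$ are $O(\Lambda^{-j/2})$. Since $q$ is scalar, the commutator has symbol $-i\{\Sigma,q\}$, up to a symbol whose derivatives are all $O(\Lambda^{-1})$. It thus satisfies (2.3), with constants independent of $T$.

*Conclusion.* For $h\le h_T$ we have $\|f_1+f_2+f_3\|\le CR_h$, with $C$ independent of $T$. Theorem 2.2 gives
$$h^{1/4}\|u\|\le CT^{1/2}R_h.$$

Choose $a$, independently of $T$, with support where $|t|<T_1$, $\chi_1=1$ and $\psi\circ\Phi_t^{-1}=1$. By Egorov's theorem and pseudolocality,
$$\mathrm{op}_h(a)w=\mathrm{op}_h(a)\,\mathrm{op}_h\big((\zeta S^{-1})\circ\Phi_t^{-1}\big)Uu+O_T(h^{3/4})R_h.$$
The lemma follows after decreasing $h_T$. ∎

### 4.3. Summation over frequencies

Cover $\{x_0\}\times\{1/2\le|\xi|\le2\}$ by finitely many open sets, on each of which one of the symbols $a_j$ of Lemma 4.1 equals $1$. Let $\phi$ be a Littlewood–Paley function supported in $1/2\le|\xi|\le2$.

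If $T$ is small and $v$ is supported in $B(x_0,T/4)$, an elliptic parametrix and pseudolocality give
$$\|\phi(hD)w\|\le C\sum_j\|\mathrm{op}_h(a_j)w\|+O_T(h^\infty)\|w\|_{H^{-1}}.$$
We multiply by $h^{1/4}$, apply Lemma 4.1, square, and sum over dyadic $h\le h_T$. The remaining frequencies are controlled by $C_T\|w\|_{H^{-1}}$. We obtain
$$\|w\|^2_{H^{-1/4}}\le CT\big(\|Lw\|^2+\|w\|^2_{H^{-1/4}}\big)+C_T\|w\|^2_{H^{-1}},$$
with $C$ independent of $T$. For small $T$ this is (4.1), and Theorem 1.2 is proved. ∎

## Appendix A. Symbols and operators

A *weight* is a positive function $w$ on $\mathbb R^{2d}$ such that $w(X+Y)\le Cw(X)\langle Y\rangle^j$ for some $C$ and $j$. Products, real powers and minima of weights are weights. The class $S(w)$ consists of the smooth symbols $a$ such that $|\partial^\alpha a|\le C_\alpha w$ for all $\alpha$.

Given a point $X$ and a number $\lambda>0$, we write $a=O_X(\lambda)$ if
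$$|\partial^\alpha a(Z)|\le C_\alpha\lambda\langle Z-X\rangle^j\quad\text{for all }Z\text{ and }\alpha,$$
with $j$ independent of $\alpha$. Thus $a\in S(w)$ if and only if $a=O_X(w(X))$ uniformly in $X$.

The product $\#$ is defined by $(a\#a')^w=a^wa'^w$. The composition theorem for the Euclidean metric ([H], Theorem 18.5.4) and translation invariance give
$$a=O_X(\lambda),\quad a'=O_X(\lambda')\quad\Longrightarrow\quad a\#a'=O_X(\lambda\lambda').\tag{A.1}$$

Let $\ell$ be real and affine, and let all derivatives of $g$ be bounded by multiples of a fixed polynomial. Then $g(\ell)^w=g(\ell^w)$. For two such functions, therefore,
$$g_1(\ell)\#g_2(\ell)=(g_1g_2)(\ell).\tag{A.2}$$

Let $e_X$ be the normalized Gaussian coherent state centered at $X$. The map $\mathcal Wu(X)=(2\pi)^{-d/2}\langle u,e_X\rangle$ is an isometry from $L^2(\mathbb R^d)$ into $L^2(\mathbb R^{2d})$. Let
$$\Gamma(X)=\pi^{-d}e^{-|X|^2},\qquad\gamma(s)=\pi^{-1/2}e^{-s^2},$$
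so that $\gamma$ is the marginal of $\Gamma$ in any unit direction. For bounded measurable $a$, the Wick quantization satisfies ([L4], Section 2.4)
$$a^{\rm Wick}:=\mathcal W^*a\mathcal W=(a*\Gamma)^w,\qquad\langle a^{\rm Wick}u,u\rangle=\int a\,|\mathcal Wu|^2dX.\tag{A.3}$$

For a weight $w$, set $\|u\|_w=\|w\,\mathcal Wu\|_{L^2}$. Then $|\langle u,v\rangle|\le\|u\|_w\|v\|_{1/w}$.

If $a\in S(w_1)$, integration by parts gives $|\langle a^we_X,e_Y\rangle|\le C_jw_1(X)\langle X-Y\rangle^{-j}$ for every $j$. By Schur's test, for any weight $w_2$,
$$\|a^wu\|_{w_2}\lesssim\|u\|_{w_1w_2},\qquad|\langle a^wu,u\rangle|\lesssim\|u\|^2_{w_1^{1/2}}.\tag{A.4}$$

For fixed $\Lambda$, every weight in Section 3 is bounded above and below. All the operators used there are therefore bounded on $L^2$.

## References

[BF] R. Beals, C. Fefferman, *On local solvability of linear partial differential equations*, Ann. of Math. 97 (1973), 482–498.

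[D1] N. Dencker, *The resolution of the Nirenberg–Treves conjecture*, Ann. of Math. 163 (2006), 405–444.

[D2] N. Dencker, *On the solvability of systems of pseudodifferential operators*, in Geometric Aspects of Analysis and Mechanics, Progr. Math. 292, Birkhäuser, 2011.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators* I–IV, Springer, 1983–1985.

[L1] N. Lerner, *Sufficiency of condition (ψ) for local solvability in two dimensions*, Ann. of Math. 128 (1988), 243–258.

[L2] N. Lerner, *Nonsolvability in $L^2$ for a first order operator satisfying condition (ψ)*, Ann. of Math. 139 (1994), 363–393.

[L3] N. Lerner, *Cutting the loss of derivatives for solvability under condition (Ψ)*, Bull. Soc. Math. France 134 (2006), 559–631.

[L4] N. Lerner, *Metrics on the Phase Space and Non-Selfadjoint Pseudo-Differential Operators*, Birkhäuser, 2010.

[LNT] N. Lerner, T. Nguyen, B. Texier, *The onset of instability in first-order systems*, J. Eur. Math. Soc. 20 (2018), 1303–1373.

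[NT] L. Nirenberg, F. Treves, *On local solvability of linear partial differential equations* I, II, Comm. Pure Appl. Math. 23 (1970), 1–38 and 459–509.

[T] B. Texier, *Approximations of pseudo-differential flows*, Indiana Univ. Math. J. 65 (2016), 243–272.

[Z] M. Zworski, *Semiclassical Analysis*, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.
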